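\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\cV}{\mathcal{V}}
\newcommand{\bA}{\mathbb{A}}\newcommand{\bC}{\mathbb{C}}
\newcommand{\bL}{\mathbb{L}}\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}\newcommand{\bH}{\mathbb{H}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\fP}{\mathfrak{P}}\newcommand{\fN}{\mathfrak{N}}
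\newcommand{\fm}{\mathfrak{m}}\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sS}{\mathsf{S}}\newcommand{\sN}{\mathsf{N}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\tZ}{\widetilde{Z}}\newcommand{\tS}{\widetilde{S}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\RHom}{\mathbf{R}\mathrm{Hom}}
\newcommand{\sHom}{\mathbf{R}\mathcal{H}om}
\newcommand{\pA}{{}^{p}\!A_Y}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\DT}{DT}\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Coh}{Coh}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\ch}{ch}

\title{\bf The DT/ncDT flop formula in each cohomological degree,
for all smooth projective 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Toda's flop formula compares the Donaldson-Thomas invariants of a
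Calabi-Yau 3-fold with those of its flop and of its non-commutative model.
We remove the Calabi-Yau condition and replace the invariants by graded
vector spaces. For every flop of smooth projective 3-folds, we prove the
formula for the individual cohomology groups of the twisted virtual
structure sheaves of Nekrasov and Okounkov, with tautological coefficients
supported away from the flopping curves. Toda's identities are recovered by
taking Euler characteristics. The main step is a splitting theorem for local
cohomology along an unstable stratum of a derived stack which need not be
quasi-smooth or shifted symplectic.
\end{abstract}

\section{Introduction}

\subsection{Motivation}
Let $X$ be a smooth projective 3-fold over $\bC$. Let $f\colon X\to Y$ be a
flopping contraction with exceptional locus $C$, and
$\phi\colon X^+\dashrightarrow X$ its flop. By Bridgeland~\cite{Br} and
Van den Bergh~\cite{VdB}, the 3-folds $X$ and $X^+$ are derived equivalent to
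each other and to two sheaves of non-commutative algebras $\pA$ on $Y$,
$p=0,-1$.

For Calabi-Yau $X$, Toda~\cite{Tod} found three identities relating the
Donaldson-Thomas (DT) invariants of these models. They extend the conifold
formula of Szendr\H{o}i~\cite{Sz}, proved in~\cite{Yo,NN}. His proof assumed
a conjecture on the local structure of the moduli stack of complexes.
Calabrese~\cite{Ca} gave another proof, through Hall algebras of perverse
coherent sheaves, and the Behrend function identities needed in the derived
category were later established in~\cite{Tod2}. Without the Calabi-Yau
condition, the comparison of $X$ with $X^+$ was obtained by degeneration, for
$(-1,-1)$-curves by Hu and Li~\cite{HuL} and for $(-2)$-curves by
Ke~\cite{Ke}. Ke allows descendents supported away from $C$, and conjectures
the formula for all flops. Kuhn, Liu and Thimm~\cite{KLT} developed
K-theoretic wall-crossing for equivariant Calabi-Yau 3-folds, and expect it to
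apply to the formulas of Toda and Calabrese.

These are all statements about numbers or K-theory classes. The familiar way
to lift them to vector spaces uses vanishing cycles, as in~\cite{DM}. It needs
a potential, and so is not available for a general $X$. There is however a
graded vector space which exists for every 3-fold: the cohomology of the
twisted virtual structure sheaf. Nekrasov and Okounkov study its Euler
characteristic, and ask in a footnote to~\cite[Section~2.2]{NO} whether the
information lost in passing to K-theory can be accessed. We show that the flop
formula holds for this finer invariant, with no condition on $X$.

\subsection{Donaldson-Thomas theory}
Let $\fP=\fP_X$ be the derived stack of perfect complexes $E$ on $X$ of rank
one with a trivialization of $\det E$. We say that $E$ has class
$(n,\beta)\in\bZ\oplus N_1(X)$ if $\chi(\cO_X)-\chi(E)=n$ and
$-\ch_2(E)=\beta$. The ideal sheaves of class $(n,\beta)$ form an open
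substack $I_n(X,\beta)\subset\fP$. It is a quasi-smooth derived scheme, and
its classical truncation is the Hilbert scheme of curves.

An \emph{orientation} is a line bundle $\cL$ on $\fP$ with
\begin{equation}\label{eq:sqrt}
\cL^{\otimes 2}\cong\det\RHom(E,E)\otimes\det\RG(E\otimes K_X)
\otimes\det\RG(E)^{-1},
\end{equation}
which is compatible with adding complexes supported on $C$
(Definition~\ref{def:or}). We show that orientations always exist, and that an
orientation for $X$ induces one for $X^+$. The complex $\cL$ on the derived
scheme $I_n(X,\beta)$ represents the twisted virtual structure sheaf
of~\cite{NO} for the 5-fold $\mathrm{Tot}(\cO_X\oplus K_X)$. If $K_X$ is
trivial, $\cL$ is a square root of the virtual canonical bundle.

Let $D\subset X$ be an effective divisor disjoint from $C$, which we also
regard as a divisor on $X^+$. An \emph{insertion} is a perfect complex $\cG$
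on the derived stack of perfect complexes on $D$, pulled back to $\fP_X$ and
$\fP_{X^+}$ by restriction. Examples are $\cO$, and all tensor products of
Schur functors and determinants of complexes $\RG(E\otimes F)$, for sheaves
$F$ supported away from $C$. We put
\[
\DT(X,\cG)=\sum_{n,\beta,j}\dim H^j\bigl(I_n(X,\beta),\cL\otimes\cG\bigr)
\,t^jx^ny^\beta .
\]
Let $\DT(X/Y)$ and $\DT_0(X)$ be the parts of $\DT(X,\cO)$ with $f_*\beta=0$
and with $\beta=0$ respectively, and let $\DT'(X/Y)=\DT(X/Y)/\DT_0(X)$.

\subsection{Non-commutative Donaldson-Thomas theory}
The category $\Coh(\pA)$ is equivalent to Bridgeland's category
${}^p\!\Per(X/Y)$ of perverse coherent sheaves. Let
$I_n(\pA,\beta)\subset\fP$ be the locus of perverse ideal sheaves of class
$(n,\beta)$, i.e.\ of subobjects of $\cO_X$ in ${}^p\!\Per(X/Y)$ whose
quotient has support of dimension at most one. It is open and quasi-smooth.
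For Calabi-Yau $X$, its truncation is the scheme which defines the ncDT
invariants of~\cite{Tod}. We put
\[
\DT(\pA,\cG)=\sum_{n,\beta,j}\dim H^j\bigl(I_n(\pA,\beta),\cL\otimes\cG\bigr)
\,t^jx^ny^\beta ,
\]
and let $\DT_0(\pA)$ be the part of $\DT(\pA,\cO)$ with $f_*\beta=0$.

\subsection{Main result}
Let $\phi_*$ and $i$ be the substitutions $y^\beta\mapsto y^{\phi_*\beta}$ and
$y^\beta\mapsto y^{-\beta}$.

\begin{thm}\label{thm:main}
Let $X$ be any smooth projective 3-fold and $f\colon X\to Y$ any flopping
contraction. For every orientation $\cL$, every insertion $\cG$ and $p=0,-1$,
the coefficients of $x^ny^\beta$ in the series above lie in $\bZ[t^{\pm1}]$,
and
\begin{align}
\DT(X/Y)&=i\circ\phi_*\DT(X^+/Y),\label{main1}\\
\DT_0(\pA)&=\DT(X/Y)\cdot\phi_*\DT'(X^+/Y),\label{main2}\\
\frac{\DT(X,\cG)}{\DT(X/Y)}&=\frac{\DT(\pA,\cG)}{\DT_0(\pA)}
=\phi_*\frac{\DT(X^+,\cG)}{\DT(X^+/Y)}.\label{main3}
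\end{align}
\end{thm}

After clearing denominators, these identities say that certain graded vector
spaces are isomorphic. For example, for each $(n,\beta)$ we have
\begin{multline*}
\bigoplus_{n_1+n_2=n}H^*(I_{n_1}(\pA,\beta),\cL\otimes\cG)\otimes
H^*(I_{n_2}(X^+,0),\cL)\\
\cong\bigoplus_{\substack{n_1+n_2=n,\ f^+_*\beta_2=0\\
\beta_1+\phi_*\beta_2=\beta}}H^*(I_{n_1}(X,\beta_1),\cL\otimes\cG)\otimes
H^*(I_{n_2}(X^+,\beta_2),\cL).
\end{multline*}

Setting $t=-1$ gives a K-theoretic flop formula for all flops of smooth
projective 3-folds, with descendents supported away from $C$. If $X$ is
Calabi-Yau, the moduli spaces have virtual dimension zero, so $\chi(\cL)$ is
the degree of the virtual class by virtual Riemann-Roch~\cite{CK,FG}. The case
$t=-1$, $\cG=\cO$ of Theorem~\ref{thm:main} is then the main theorem
of~\cite{Tod}.

We do not claim that the isomorphisms are canonical. Nor do we treat
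insertions meeting $C$, or stable pairs.

\subsection{Outline of the proof}
We pass from $I_n(X,\beta)$ to $I_n(\pA,\beta)$ by varying a slope $\mu\le0$.
The destabilizing sheaves are supported on $C$, where $K_X$ is trivial. On a
wall, the stack $M$ of semistable objects has two stratifications, one for
each adjacent chamber. It is not quasi-smooth, because $\Ext^3$ does not
vanish, and we extend $\cL$ to it by means of the dualizing complex. A weight
computation in the style of Teleman~\cite{Te} and Halpern-Leistner~\cite{HL}
identifies the local cohomology along each stratum with the cohomology of its
center.

The main point is that the connecting maps of the local cohomology sequences
vanish. For singular cohomology, Atiyah and Bott~\cite{AB} prove this using
the action of characteristic classes. These classes do not act on coherent
cohomology, and we build a substitute from $\Ext^3$. We present $M$ as the
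zero locus of a function of degree $-1$ on a quasi-smooth stack. Koszul
duality, as in~\cite{GKM,AG}, then turns the dualizing complex into a module
supported on the space of pairs $(E,\varphi\colon E\to E\otimes K_X)$. The
cohomology of the complement of a stratum is supported on a closed cone in
this space. The contribution of the stratum is invariant under translation in
a direction outside that cone, and this forces the connecting map to be zero.

\subsection{Content of the paper}
Section~\ref{sec:pre} recalls flops and defines orientations.
Section~\ref{sec:stab} describes the stability conditions.
Section~\ref{sec:wall} proves the splitting theorem, and
Section~\ref{sec:proof} deduces Theorem~\ref{thm:main}. The proofs of three
technical statements are postponed to Section~\ref{sec:tech}.

\subsection{Notation and convention}
We work over $\bC$. Functors and fiber products are derived, except for $f_*$.
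The cotangent and tangent complexes are $\bL$ and $\bT$, and cohomology
sheaves are $\cH^j$. Points are closed points. We fix an ample divisor $H$ on
$X$ and put $\deg F=H\cdot[F]$ for a sheaf $F$ of dimension at most one. We
write $U=X\setminus C$, which is also an open subset of $X^+$.

\section{Preliminaries}\label{sec:pre}

\subsection{Flops and perverse coherent sheaves}\label{subsec:flop}
As in~\cite{Tod}, a flopping contraction is a birational morphism
$f\colon X\to Y$ onto a normal projective Gorenstein variety, which is an
isomorphism in codimension one and has relative Picard number one. Thus
$N_1(X/Y)\cong\bZ$, $\mathbf{R}f_*\cO_X=\cO_Y$ and $K_X=f^*K_Y$. The flop
$f^+\colon X^+\to Y$ is smooth and projective. The isomorphism
$\phi_*\colon N_1(X^+)\to N_1(X)$ is dual to the strict transform of divisors.

At a point of $f(C)$, the completed local ring of $Y$ is a hypersurface double
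point, and its covering involution acts as $-1$ on the class group. This
involution lifts to an isomorphism between the completions of $X$ and $X^+$
along the exceptional fibers~\cite{Ko}. It takes a curve class $\gamma$ on $X$
to the class $\gamma^+$ with $\phi_*\gamma^+=-\gamma$.

Let $\cC\subset\Coh(X)$ consist of the sheaves whose support has finite image
in $Y$. By~\cite[Section~3]{VdB}, ${}^p\!\Per(X/Y)$ is the tilt
$\langle{}^p\cF[1],{}^p\mathcal{T}\rangle$ of $\Coh(X)$. Here ${}^{-1}\cF$
consists of the sheaves $F$ with $f_*F=0$, and ${}^0\cF$ of those which in
addition receive no non-zero map from a sheaf with $\mathbf{R}f_*=0$. The
category ${}^p\mathcal{T}$ consists of the sheaves with no non-zero map to
${}^p\cF$. A quotient $A\in\cC$ of $\cO_X$, or of a sheaf with
$\mathbf{R}f_*=0$, has $H^1(A)=0$. It follows that
\begin{equation}\label{eq:pF}
\begin{aligned}
{}^{-1}\cF&=\{F\in\cC:\chi(A)\le0\text{ for all }A\subset F\},\\
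{}^{0}\cF&=\{F\in\cC:\chi(A)<0\text{ for all }0\ne A\subset F\}.
\end{aligned}
\end{equation}
By~\cite{Br,VdB}, there is an $\cO_Y$-linear Fourier-Mukai equivalence
$\Phi\colon D^b(X^+)\to D^b(X)$ which is the identity over $U$, takes
$\cO_{X^+}$ to $\cO_X$, and takes ${}^{-1}\!\Per(X^+/Y)$ to
${}^0\!\Per(X/Y)$.

\subsection{Dualizing complexes}
We only take cohomology on quotients $M=[R/G]$, where $G$ is connected and
reductive, and $R$ is an equivariant derived closed subscheme of a smooth
variety $B$. The dualizing complex $\omega_M$ (see~\cite{GR}) is given by the
equivariant complex $\omega_R[-\dim G]$, where
$\omega_R=\sHom_B(\cO_R,\omega_B)$. It is bounded below, with coherent
cohomology sheaves, and $\omega_{M\times M'}=\omega_M\boxtimes\omega_{M'}$.

If $g$ is quasi-smooth of virtual relative dimension $r$, then
\begin{equation}\label{eq:gor}
g^!(-)\cong g^*(-)\otimes\det\bL_g[r].
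\end{equation}
We need this only for a closed immersion followed by a smooth projection. For
a closed immersion it follows by deformation to the normal bundle~\cite{KR},
because a $\Gm$-equivariant line bundle on $M\times\bA^1$ has isomorphic
fibers over $0$ and $1$.

\subsection{Orientations}
The tangent complex of $\fP$ is the traceless part $\RHom(E,E)_0[1]$;
see~\cite{TV,STV}. Hence $\det\bL_\fP$ is $K(E):=\det\RHom(E,E)$.

Choose a rational 3-form $\Omega$ on $Y$ with divisor $D_1-D_2$, where the
$D_j$ are effective Cartier divisors disjoint from $f(C)$. On $X$, the complex
$\Xi=K_X|_{D_1}\oplus\cO_{D_2}[1]$ is supported in $U$ and has class
$[K_X]-[\cO_X]$. Put
\[
\tau(E)=\det\RG(E\otimes\Xi),\qquad\cD(E,F)=\det\RHom(E,F).
\]
The right side of (\ref{eq:sqrt}) is $K\tau:=K\otimes\tau$. Serre duality
gives
\begin{equation}\label{eq:serre}
\cD(F,E)\cong\cD(E,F\otimes K_X)\cong\cD(E,F)\otimes\cD(E,F\otimes\Xi).
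\end{equation}
If $F$ is supported on $C$, then $F\otimes\Xi=0$. So, also in families,
\begin{equation}\label{eq:sum}
K\tau(E\oplus F)\cong K\tau(E)\otimes K(F)\otimes\cD(E,F)^{\otimes2}.
\end{equation}

For a family $F$ supported on $C$, the line bundle $\det F$ is trivialized
over $U$. If the base is classical, this trivialization extends uniquely over
$X$, since $C$ has codimension two. Hence a single complex $F$ supported on
$C$ defines a map $E\mapsto E\oplus F$ from $\fP$ to itself. If $\cL$ is a
square root of $K\tau$, then by (\ref{eq:sum}) so is
\[
(F\cdot\cL)(E):=\cL(E\oplus F)\otimes\cD(E,F)^{-1}.
\]
We have $F\cdot(F'\cdot\cL)\cong(F\oplus F')\cdot\cL$ as square roots.

\begin{defi}\label{def:or}
An \emph{orientation} is a square root $\cL$ of $K\tau$ on $\fP$ such that
$F\cdot\cL\cong\cL$ as square roots, for all $F\in D^b(X)$ supported on $C$.
\end{defi}

\begin{prop}\label{prop:or}
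Orientations exist.
\end{prop}
The proof is in Section~\ref{sec:tech}. For related constructions
see~\cite[Section~6]{NO} and~\cite{JU}.

\begin{lem}\label{lem:Phi}
The map $E\mapsto\Phi(E)\otimes(\det\Phi(E))^{-1}$ is an isomorphism
$\fP_{X^+}\to\fP_X$. It takes the class $(n,\beta)$ to $(n,\phi_*\beta)$,
preserves $K$, $\tau$ and insertions, and pulls an orientation back to an
orientation.
\end{lem}
\begin{proof}
The line bundle $\det\Phi(E)$ is trivialized over $U$, and over all of $X$ if
the base is classical. So on truncations the map is $\Phi$, which is an
isomorphism. On tangent complexes it is the isomorphism induced by $\Phi$
between the quotients of $\RHom(E,E)[1]$ and $\RHom(\Phi E,\Phi E)[1]$ by
$\RG(\cO_Y)[1]$. Neither $\RHom(E,E)$ nor $E|_U$ changes, so $K$, $\tau$ and
insertions are preserved. The functor $\Phi$ preserves $\cO$, the Euler
pairing, and first Chern classes viewed as divisor classes on $U$. This gives
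the claim on $(n,\beta)$. Finally, $\Phi$ preserves the condition of being
supported over $f(C)$. It is $\cO_Y$-linear and the Serre functor is
$\otimes K_Y[3]$, so it respects (\ref{eq:serre}) up to constants.
\end{proof}

From now on we fix $\cL$ and $\cG$, and use the induced orientation on $X^+$.

\section{Stability conditions on rank one sheaves}\label{sec:stab}

\subsection{Semistable sheaves}
For real $\mu\le0$ and $A\in\cC$, put $\theta_\mu(A)=\chi(A)-\mu\deg A$. Let
$\cS_\mu$ be the category of $F\in\cC$ such that $\theta_\mu(F)=0$ and
$\theta_\mu(A)\le0$ for all $A\subset F$. Its non-zero objects are the
semistable one-dimensional sheaves of slope $\mu$ supported on $C$.

\begin{defi}
Let $M_\mu(n,\beta)\subset\fP$ be the locus of sheaves $E$ of class
$(n,\beta)$ such that the torsion subsheaf of $E$ lies in $\cC$, and
\begin{itemize}
\item[$(-)$] $\theta_\mu(A)\le0$ for all subsheaves $A\in\cC$ of $E$,
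\item[$(+)$] $\theta_\mu(A)\ge0$ for all quotients $A\in\cC$ of $E$.
\end{itemize}
Let $M^\pm_\mu(n,\beta)$ be the locus where the inequality $(\pm)$ is strict
for all $A\neq0$.
\end{defi}

\begin{lem}\label{lem:bound}
(i) These loci are open substacks of finite type. The degrees of the
subsheaves and quotients in $\cS_\mu$ of the objects of $M_\mu(n,\beta)$ are
bounded.

(ii) For fixed $(n,\beta)$, the stack $M_\mu$ is locally constant in $\mu$
outside a finite set. For small $\varepsilon>0$ we have
$M_\mu^-=M_{\mu-\varepsilon}$, and $M_\mu^+=M_{\mu+\varepsilon}$ if $\mu<0$.
For $\mu\ll0$ we have $M_\mu(n,\beta)=I_n(X,\beta)$.

(iii) There is a constant $c$, depending only on $f_*\beta$, such that
$M_\mu(n,\beta)$ is empty unless $n\ge-c$ and $H\cdot\beta\le n+c$.
\end{lem}
The proof is in Section~\ref{sec:tech}.

\begin{lem}\label{lem:ends}
We have $M_0^-(n,\beta)=I_n({}^0\!A_Y,\beta)$ and
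$M_0^+(n,\beta)=I_n({}^{-1}\!A_Y,\beta)$.
\end{lem}
\begin{proof}
An exact sequence $0\to E\to\cO_X\to F\to0$ in ${}^p\!\Per(X/Y)$ gives
$\cH^{-1}(E)=0$ and an exact sequence of sheaves
\[
0\to\cH^{-1}(F)\to E\to\cO_X\to\cH^0(F)\to0.
\]
So a perverse ideal sheaf is a sheaf in ${}^p\mathcal{T}$ whose torsion
subsheaf lies in ${}^p\cF$. Conversely, for such a sheaf $E\in\fP$ the cone of
$E\to E^{\vee\vee}=\cO_X$ lies in ${}^p\!\Per(X/Y)$ and has support of
dimension at most one. Now apply (\ref{eq:pF}).
\end{proof}

The complex $\bT_{M_\mu}$ has amplitude $[-1,2]$. Its top cohomology at $E$ is
dual to the space $\Hom(E,E\otimes K_X)_0$ of traceless maps.

\begin{lem}\label{lem:image}
Let $E\in M_\mu$, and let $\varphi$ be a traceless map $E\to E\otimes K_X$ or
$E\to E$. Then the image of $\varphi$ lies in $\cS_\mu$, and is isomorphic to
both a subsheaf and a quotient of $E$. In particular $M_\mu^\pm$ are
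quasi-smooth derived algebraic spaces.
\end{lem}
\begin{proof}
As $E$ has rank one, $\varphi$ vanishes generically. So its image lies in the
torsion subsheaf, which is supported on $C$, where $K_X$ is trivial. Now use
$(-)$ and $(+)$.
\end{proof}

\subsection{The two stratifications}\label{subsec:strata}
For $E\in M_\mu$, let $d^-(E)$ be the maximal degree of a subsheaf in
$\cS_\mu$, and $d^+(E)$ the maximal degree of a quotient in $\cS_\mu$. A
subsheaf or quotient $A\in\cC$ of $E$ lies in $\cS_\mu$ if and only if
$\theta_\mu(A)=0$, which is a numerical condition. Since Quot schemes are
proper, $d^\pm$ are upper semicontinuous. We have $M_\mu^\pm=\{d^\pm=0\}$.

By the additivity of $\theta_\mu$, a sheaf $E$ lies in $M_\mu$ with $d^-(E)=d$,
resp.\ $d^+(E)=d$, if and only if there is an exact sequence
\begin{equation}\label{eq:HN}
0\to F\to E\to I\to0,\qquad\text{resp.}\qquad0\to I\to E\to F\to0,
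\end{equation}
with $F\in\cS_\mu$ of degree $d$ and $I\in M_\mu^-$, resp.\ $I\in M_\mu^+$.
The sequence is unique, because
\begin{equation}\label{eq:homvan}
\Hom(\cS_\mu,M_\mu^-)=0,\qquad\Hom(M_\mu^+,\cS_\mu)=0.
\end{equation}

For $l\gg k\gg0$, the complexes $\RG(E(kH))$ and $\RG(E(lH))$ are vector
bundles on $M_\mu(n,\beta)$. Let $R$ be the space of frames of the first one
and of the determinant of the second. Then $M_\mu(n,\beta)=[R/G]$ with
$G=\GL_r\times\Gm$. The truncation of $R$ is affine over the $\Gm$-torsor of
an ample line bundle on an open subset of a Quot scheme. Hence it is
quasi-affine.

\section{Wall-crossing via local cohomology}\label{sec:wall}
This section is independent of the geometry of $X$.

\subsection{The splitting theorem}
Let $M=[R/G]$, where $G$ is connected reductive and $R$ is a derived scheme of
finite presentation. We assume that the truncation of $R$ is quasi-affine, and
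that $\bL_R$ has amplitude $[-2,0]$. Let
\[
\Sigma=\Spec\Sym\cH^2(\bT_M)
\]
be the classical cone over $M$ with fibers $H^{-2}(\bL_M|_z)$. We use the same
letter for its pullback to $R$.

Let $\lambda\colon\Gm\to G$ be a cocharacter, with centralizer $L$ and
parabolic subgroup $P$. Weights are taken with respect to $\lambda$, and are
indicated by superscripts; the Lie algebra of $P$ is $\fg^{\ge0}$. Let $\tZ$
be a union of components of the derived fixed locus of $\lambda$ in $R$, and
let $\tS$ be the derived locus attracted to $\tZ$. Concretely, take a local
semi-free model of $\cO_R$ with homogeneous generators. Then $\cO_{\tS}$ is
its quotient by the generators of positive weight, and $\cO_{\tZ}$ is the
weight zero part of $\cO_{\tS}$; see~\cite[Section~1]{HL}. Put $Z=[\tZ/L]$ and
$S=[\tS/P]$. Let $\bT^+$ be the positive weight part of $\bT_M|_Z$. The weight
zero part is $\bT_Z$.

Finally, let $\cA$ be a perfect complex on $M$ which is pulled back from a
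quasi-smooth stack $M_0$, and put $\cA_Z=\cA|_Z\otimes\det(\bT^+)^{-1}$.

\begin{thm}\label{thm:split}
Assume the following.
\begin{itemize}
\item[(a)] The map $S\to M$ is a closed immersion.
\item[(b)] $H^2(\bT^+|_z)=0$ for all $z\in Z$.
\item[(c)] $\cA_Z$ has weight zero.
\item[(d)] There is $\xi\in H^{-2}(Z,\cO_Z)$ such that, for all $z\in Z$, the
vector $d\xi(z)\in H^{-2}(\bL_Z|_z)\subset\Sigma_z$ is non-zero and lies
outside the closure of $\Sigma|_{M\setminus S}$.
\end{itemize}
Then for every $j$ there is a short exact sequence
\[
0\to H^{j+\rk\bT^+}(Z,\omega_Z\otimes\cA_Z)\to H^j(M,\omega_M\otimes\cA)
\to H^j(M\setminus S,\omega_M\otimes\cA)\to0 .
\]
\end{thm}

The rest of this section is the proof.

\subsection{Quasi-smooth thickenings}
We first embed $R$. Let $g$ be a function on the truncation of $R$ whose
non-vanishing locus is affine. The obstruction to lifting a function through
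one stage of the Postnikov tower of $\cO_R$ is a derivation with values in a
higher cohomology group. This group is $g$-power torsion, and is zero for all
but finitely many stages. So a power of $g$ lifts to $H^0(R,\cO_R)$. It
follows that finitely many elements of $H^0(R,\cO_R)$ define an immersion.
Taking their $G$-span, we get a representation $\bA$ of $G$ and an equivariant
closed immersion of $R$ into an invariant open subset $B\subset\bA$.

Let $\fm\subset\bC[\bA]$ be the ideal of $\bA\setminus B$. The open sets $B_g$
with $g\in\fm$ are affine. Hence:
\begin{itemize}
\item[$(*)$] If a quasi-coherent complex $\cF$ on $B$ has $\cH^j(\cF)=0$ for
$j>a$, then $H^j(B,\cF)$ is $\fm$-power torsion for $j>a$, and zero for
$j\gg0$.
\end{itemize}

For a representation $W$ of $G$, put $\Lambda_W=\cO_B\otimes\Sym(W^\vee[1])$,
an exterior algebra.

\begin{defi}
A \emph{thickening} consists of a representation $W$, an equivariant
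quasi-smooth derived closed subscheme $Q\subset B$, an equivariant map of
algebras $\Lambda_W\to\cO_Q$, an equivariant isomorphism
$\cO_Q\otimes_{\Lambda_W}\cO_B\cong\cO_R$, and an extension of $M\to M_0$ to
$[Q/G]$.
\end{defi}

The map $R\to Q$ is an isomorphism on truncations, and
$\bL_{R/Q}=W^\vee[2]\otimes\cO_R$. So, given the other data, $Q$ is
quasi-smooth if and only if $H^{-2}(\bL_R|_r)\to W^\vee$ is injective for all
$r\in R$. In particular a thickening embeds $\Sigma$ in $B\times W^\vee$.

Let $V\subset\fm^N$ be a finite-dimensional subrepresentation with no common
zero on $B$, and put $W'=W\otimes V$. The surjection
$W'\otimes\cO_B\to W\otimes\cO_B$ induces $\Lambda_W\to\Lambda_{W'}$, and
$\cO_Q\otimes_{\Lambda_W}\Lambda_{W'}$ is again a thickening. We call it a
\emph{refinement}. For $k\geq1$, the induced maps on $\bigwedge^kW^\vee$ and
$\Sym^kW^\vee$ have matrix entries in $\fm^N$. Therefore, for $N\gg0$, a
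refinement kills any given $\fm$-power torsion class with coefficients in one
of these spaces.

\begin{lem}\label{lem:thick}
A thickening exists.
\end{lem}
\begin{proof}
We deform $M$, together with its map to $[B/G]\times M_0$, over the quotients
$\Lambda_W/\Lambda_W^{>k}$ for $k=1,2,\dots$. Here $\Lambda_W^{>k}$ is spanned
by the exterior powers above the $k$-th. We use the obstruction theory for
square-zero extensions~\cite[Section~7.4]{Lu}. Let $\bT'$ be the pullback to
$R$ of the tangent complex of $M$ relative to $[B/G]\times M_0$. Since $M_0$
is quasi-smooth, $\cH^j(\bT')=0$ for $j>2$, and $\cH^2(\bT')\to\cH^2(\bT_R)$
is surjective.

Deformations with $k=1$ are classified by $\Hom_G(W,H^2(R,\bT'))$. By
localizing at elements of $\fm$, we see that $H^2(R,\bT')$ generates
$\cH^2(\bT')$. Let $W$ be a finite-dimensional subrepresentation which
generates it. Then $H^{-2}(\bL_R|_r)\to W^\vee$ is injective for all $r$, and
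this remains true after refinement.

For $k\ge2$, the obstruction to passing from $k-1$ to $k$ lies in
\[
\Bigl(H^{k+2}(R,\bT')\otimes{\textstyle\bigwedge^k}W^\vee\Bigr)^G,
\]
and is functorial in the base. By $(*)$ it is $\fm$-power torsion, so it
vanishes after refining the partial deformation. Again by $(*)$, the group
$H^{k+2}(R,\bT')$ is zero for $k$ larger than a bound independent of $W$. So
after finitely many refinements we obtain a deformation over $\Lambda_W$.
\end{proof}

Let $B^0=B\cap\bA^0$. Let $Q^0$ and $Q^+$ be the parts of the fixed and
attracting loci of $Q$ with the same underlying sets as $\tZ$ and $\tS$. These
constructions commute with fiber products. So $\cO_{Q^0}$ and $\cO_{Q^+}$ are
algebras over $\Lambda_{W^0}$ and $\Lambda_{W^{\ge0}}$, with fibers
$\cO_{\tZ}$ and $\cO_{\tS}$. Note that $Q^0$ is closed in $B^0$.

\begin{lem}\label{lem:eta}
After a refinement, there is an $L$-invariant section $\eta$ of
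$(W^0)^\vee\otimes\cO_{B^0}$ such that $\eta(z)=\pm d\xi(z)$ for $z\in\tZ$,
and such that the image of $\eta$ under $\Lambda_{W^0}\to\cO_{Q^0}$ is zero in
$H^{-1}(Q^0,\cO)^L$.
\end{lem}
\begin{proof}
The Koszul resolution of $\cO_{B^0}$ over $\Lambda_{W^0}$ gives an exhaustive
increasing filtration $F_k$ of $\cO_{\tZ}$, with graded pieces
$\cO_{Q^0}\otimes\Sym^k(W^0)^\vee[2k]$. It is compatible with refinements. The
class $\xi$ lifts to $H^{-2}(B^0,F_k)^L$ for some $k$.

If $k\ge2$, the image of this lift in
$H^{2k-2}(Q^0,\cO)\otimes\Sym^k(W^0)^\vee$ is $\fm$-power torsion by $(*)$.
After a refinement it vanishes, and $\xi$ lifts to $F_{k-1}$. So we may assume
that $k=1$.

Let $\eta\in(H^0(Q^0,\cO)\otimes(W^0)^\vee)^L$ be the image of the lift in
$F_1/F_0$. By the long exact sequence, $\eta$ maps to zero in
$H^{-1}(Q^0,\cO)$. The relative differential
$\cO_{\tZ}\to\bL_{\tZ/Q^0}=(W^0)^\vee[2]\otimes\cO_{\tZ}$ kills $F_0$ and is
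the natural map on $F_1/F_0$. So $\eta(z)=\pm d\xi(z)$. Finally, the cokernel
of $\bC[\bA^0]\to H^0(Q^0,\cO)$ is $\fm$-power torsion. After one more
refinement, $\eta$ therefore lifts to a section on $B^0$, which we can take to
be invariant because $L$ is reductive.
\end{proof}

We fix such a thickening. The complex $\cA$ extends to $[Q/G]$, since it comes
from $M_0$.

\subsection{Koszul duality}
Put $\sS_W=\cO_B\otimes\Sym(W[-2])$. It is the algebra of functions on
$B\times W^\vee$, with the linear functions in degree two. For a bounded below
dg $\Lambda_W$-module $\cE$, put
\begin{equation}\label{eq:koszul}
\cK_W(\cE)=\sHom_{\Lambda_W}(\cO_B,\cE)
=\Bigl(\cE\otimes_{\cO_B}\sS_W,\ d_\cE+\sum_jw_j^\vee\otimes w_j\Bigr),
\end{equation}
where $w_j$ and $w_j^\vee$ are dual bases. This is a dg $\sS_W$-module. By
adjunction,
\[
\cV:=\omega_R\otimes\cA=\cK_W(\omega_Q\otimes\cA).
\]
Thus $\cV$ is a $G$-equivariant dg $\sS_W$-module.

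Let $\Delta\subset B\times W^\vee$ be a closed cone. A dg $\sS_W$-module is
\emph{supported on} $\Delta$ if it becomes acyclic after inverting any local
homogeneous function vanishing on $\Delta$. There is a universal map
$\RG_\Delta\cF\to\cF$ from a module supported on $\Delta$. It is given by
$\RG_\Delta\cF=\cF\otimes_{\sS_W}\RG_\Delta\sS_W$, where $\RG_\Delta\sS_W$ is
the usual graded local cohomology complex.

\begin{lem}\label{lem:supp}
The module $\cV$ is supported on $\Sigma$.
\end{lem}
\begin{proof}
The claim is local on $B$, so we may take $\cA=\cO$. We may also assume that
$\cO_Q$ is the Koszul complex of a section $s$ of a vector bundle $E$. Then
$\Lambda_W\to\cO_Q$ is given by a map $\sigma\colon E\to W\otimes\cO_B$ with
$\sigma(s)=0$, and
\[
\Sigma=\{(b,\varphi):s(b)=0,\ \varphi\circ\sigma(b)=0\}.
\]
Up to a shift and a line bundle, $\cV$ is $\bigwedge^\bullet E\otimes\sS_W$
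with differential $s\wedge+\,\iota_\sigma$. Multiplication by a component of
$s$, or of $\sigma\in E^\vee\otimes W$, is null-homotopic. The homotopy is a
contraction in the first case and a wedge product in the second.
\end{proof}

\subsection{Local cohomology along the stratum}
By (a), the map $\fg^{<0}\to\bA^{<0}$ given by the action is injective at each
point of $\tZ$. Choose an $L$-invariant open subset $B^0_\circ\subset B^0$
with $B^0_\circ\cap R=\tZ$, on which this map is injective and $\eta$ has no
zeros. Put $B^+=B_\circ^0\times\bA^{>0}\subset B$, with projection
$q\colon B^+\to B_\circ^0$. The map
\[
\alpha\colon G\times_PB^+\to B
\]
is unramified, and its normal bundle $\nu$ has negative weights. As a set,
$\alpha^{-1}(R)=G\times_P\tS$. We also write $S$ for its image in $B$. For a
$G$-equivariant complex $\cF$ on $B$, put
\[
\Psi(\cF)=q_*(\alpha^!\cF|_{B^+}).
\]
This is an $L$-equivariant complex on $B^0_\circ$, graded by weight. Let
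$\Psi(\cF)_0$ be its part of weight zero. The next lemma is Teleman's
argument~\cite{Te}.

\begin{lem}\label{lem:tel}
If $\cF$ is supported on $R$ and $\Psi(\cF)$ has no positive weights, there is
a functorial isomorphism
$\RG_S(B,\cF)^G\cong\RG(B^0_\circ,\Psi(\cF)_0)^L$.
\end{lem}
\begin{proof}
By (a), $\alpha$ becomes a regular closed immersion after completion along
$S$. Filtering by powers of its ideal, we get an exhaustive filtration of
$\RG_S(B,\cF)^G$ with graded pieces
\[
\RG(B^+,\alpha^!\cF\otimes\Sym^k\nu)^P,\qquad k\ge0.
\]
Derived $P$-invariants are computed by taking $L$-invariants in the
Chevalley-Eilenberg complex of $\fg^{>0}$, and $L$-invariants have weight
zero. Both $\nu$ and $(\fg^{>0})^\vee$ have negative weights. So only the term
with $k=0$ and Chevalley-Eilenberg degree zero contributes.
\end{proof}

Put $u=\dim G/P$. By base change,
\[
\alpha^!\cV|_{B^+}=\omega_{R\times_BB^+}\otimes\cA\otimes\det(\fg^{>0})[u].
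\]

\begin{lem}\label{lem:top}
The complex $\Psi(\cV)$ has no positive weights. The trace map
$\omega_{\tS}\to\omega_{R\times_BB^+}$ induces isomorphisms
\begin{equation}\label{eq:top}
\Psi(\cV)_0\cong q_*\bigl(\omega_{\tS}\otimes\cA\otimes\det(\fg^{>0})[u]\bigr)_0
\cong\omega_{\tZ}\otimes\cA_Z[\rk\bT^++2u].
\end{equation}
\end{lem}
\begin{proof}
The restriction to $\tZ$ of $\bT_{\tS/\tZ}$ is the positive weight part of
$\bT_R|_{\tZ}$. By (b) it has amplitude $[0,1]$. This condition is open and
$\lambda$-invariant, so $\tS\to\tZ$ is quasi-smooth. In K-theory we have
$\bT_{\tS/\tZ}|_{\tZ}=\bT^++\fg^{>0}$. So (\ref{eq:gor}) gives
\[
\omega_{\tS}\otimes\cA\otimes\det(\fg^{>0})[u]
\cong q^*\omega_{\tZ}\otimes\cA'[\rk\bT^++2u],
\]
where $\cA'$ is perfect on $\tS$ and $\cA'|_{\tZ}=\cA_Z$. The algebra
$\cO_{\tS}$ has no positive weights, and its weight zero part is $\cO_{\tZ}$.
By (c), this complex therefore has no positive weights, and its weight zero
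part is the last term of (\ref{eq:top}).

It remains to show that the cone of the trace map contributes only negative
weights. This is local on $B^0_\circ$. Take a semi-free model of
$\cO_{R\times_BB^+}$ over $\cO_{B^+}$ with homogeneous generators of negative
degree, finitely many in each degree. The generators of positive weight
generate a dg ideal $J$, with quotient $\cO_{\tS}$. The $J$-adic filtration is
finite in each degree. Dually, $\omega_{R\times_BB^+}\otimes\cA$ has an
exhaustive filtration with graded pieces
\[
\sHom_{\tS}\bigl(\Sym^k(J/J^2),\ \omega_{\tS}\otimes\cA\bigr),\qquad k\ge0,
\]
and the piece with $k=0$ is the source of the trace map. The module
$\Sym^k(J/J^2)$ is semi-free over $\cO_{\tS}$ on generators of weight at least
$k$. So the $k$-th piece contributes only weights $\le-k$.
\end{proof}

Since $\dim G=\dim L+2u$, Lemmas~\ref{lem:tel} and~\ref{lem:top} give
\begin{equation}\label{eq:loc}
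\RG_S(M,\omega_M\otimes\cA)\cong\RG(Z,\omega_Z\otimes\cA_Z)[\rk\bT^+].
\end{equation}

\subsection{Vanishing of the connecting map}
By (\ref{eq:loc}), it remains to prove that the connecting map from the
cohomology of $M\setminus S$ to the local cohomology along $S$ is zero.

Let $\Delta\subset\Sigma$ be the union of the zero section and the closure of
$\Sigma|_{R\setminus S}$. Put $\Delta^0=\Delta\cap(\tZ\times(W^0)^\vee)$. We
view $\Psi(\cV)$ as a module over the subalgebra $\sS_{W^0}$ of functions on
$B^0_\circ\times(W^0)^\vee$, which has weight zero.

\medskip\noindent{\bf Step 1.} \emph{It suffices to show that the map
$\RG_{\Delta^0}\Psi(\cV)_0\to\Psi(\cV)_0$ is zero as a map of $L$-equivariant
complexes on $B^0_\circ$.}

By (b) and the graded Nakayama lemma, the restriction of $\cH^2(\bT_R)$ to the
truncation of $\tS$ has no positive weights. Hence
$\Sigma|_{\tS}\subset B^+\times(W^\vee)^{\ge0}$. So every point
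$a\in\Sigma|_{\tS}$ has a limit $\lim_{s\to0}\lambda(s)a$, which is its
projection to $B^0_\circ\times(W^0)^\vee$. The points whose limit lies in
$\Delta^0$ form a closed $P$-invariant cone. Let $\Delta_1\subset\Sigma|_S$ be
its $G$-saturation. It is closed because $G/P$ is proper. It contains
$\Delta\cap\Sigma|_S$ because $\Delta$ is closed and $G$-invariant.

Let $\jmath$ be the inclusion of $B\setminus S$ in $B$. By
Lemma~\ref{lem:supp}, $\jmath_*\jmath^*\cV$ is supported on $\Delta$. The
connecting map $\jmath_*\jmath^*\cV[-1]\to\RG_S\cV$ is $\sS_W$-linear, so it
factors through $\RG_\Delta\RG_S\cV$, and hence through
$\RG_{\Delta_1}\cV$.

The module $\cV|_{B^+}$ is supported on $\Sigma|_{\tS}$. On this set,
$\Delta_1$ is the preimage of $\Delta^0$. Therefore
\[
\Psi(\RG_{\Delta_1}\cV)=\RG_{\Delta^0}\Psi(\cV).
\]
The cone $\Delta^0$ is locally defined by functions of weight zero. So this
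complex has no positive weights, and its weight zero part is
$\RG_{\Delta^0}\Psi(\cV)_0$. Now apply Lemma~\ref{lem:tel} to the map
$\RG_{\Delta_1}\cV\to\cV$.

\medskip\noindent{\bf Step 2.} \emph{Let $\overline W\subset
W^0\otimes\cO_{B^0_\circ}$ be the kernel of $\eta$. Then
$\Psi(\cV)_0\cong\overline\cV\otimes_{\sS_{\overline W}}\sS_{W^0}$ for an
$L$-equivariant dg $\sS_{\overline W}$-module $\overline\cV$.}

The trace map of Lemma~\ref{lem:top}, tensored with $\cA$, is the composite
\[
\cK_{W^{\ge0}}(\omega_{Q^+}\otimes\cA)\to\cK_W(\omega_{Q^+}\otimes\cA)
\to\cK_W(\omega_{Q\times_BB^+}\otimes\cA).
\]
Both arrows are $\sS_{W^0}$-linear. We have
$\cK_{W^{\ge0}}=\cK_{W^0}\circ\cK_{W^{>0}}$. The complex
$\cK_{W^{>0}}(\omega_{Q^+}\otimes\cA)$ is a bounded below
$\cO_{Q^+}$-module, so each weight component of its pushforward by $q$ is an
$\cO_{Q^0}$-module. By (\ref{eq:top}), we conclude that
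\[
\Psi(\cV)_0\cong\cK_{W^0}(\cE)
\]
as $\sS_{W^0}$-modules, for a bounded below $L$-equivariant
$\cO_{Q^0}$-module $\cE$.

The algebra $\Lambda_{\overline W}$ is the derived quotient of $\Lambda_{W^0}$
by the odd generator $\eta$. By Lemma~\ref{lem:eta}, the map
$\Lambda_{W^0}\to\cO_{Q^0}$ factors equivariantly through it. So we can
represent $\cE$ by a dg $\Lambda_{\overline W}$-module. Formula
(\ref{eq:koszul}) then gives
$\cK_{W^0}(\cE)=\cK_{\overline W}(\cE)\otimes_{\sS_{\overline W}}\sS_{W^0}$.

\medskip\noindent{\bf Step 3.} \emph{The map
$\RG_{\Delta^0}\sS_{W^0}\to\sS_{W^0}$ is zero as a map of $L$-equivariant
$\sS_{\overline W}$-modules.}

The projection from $T=B^0_\circ\times(W^0)^\vee$ to the total space
$\overline T$ of $\overline W^\vee$ is a torsor under the line spanned by
$\eta$. By (d), this line meets the fibers of the cone $\Delta^0$ only at the
origin. Hence $\Delta^0\to\overline T$ is finite.

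Compactify $T$ to a $\mathbb{P}^1$-bundle $\pi\colon T'\to\overline T$ by
adding a section $T_\infty$. Everything is equivariant for $L$ and for
scaling. By finiteness, $\Delta^0$ is closed in $T'$, and it is disjoint from
$T_\infty$. So, after pushing forward to $\overline T$, the map
$\RG_{\Delta^0}\cO_T\to\cO_T$ factors through
\[
\pi_*\cO_{T'}(-T_\infty)=0 .
\]
This proves the claim.

\medskip
By Step~2, the map in Step~1 is obtained from the map in Step~3 by tensoring
with $\overline\cV$ over $\sS_{\overline W}$. So it is zero, and
Theorem~\ref{thm:split} is proved.\qed

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Contributions of rank zero objects}
Let $N=N(m,\gamma)$ be the derived stack of sheaves $F\in\cS_\mu$ with
$\chi(F)=-m$ and $[F]=\gamma\in N_1(X/Y)$. Here $m=-\mu H\cdot\gamma\ge0$. It
is open in the derived stack of sheaves on $X$, and depends only on the
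completion of $X$ along $C$.

\begin{lem}\label{lem:xi}
There is $\xi\in H^{-2}(N,\cO_N)$ whose differential at each $F$ is, up to a
non-zero constant,
$\Omega\cdot\mathrm{id}_F\in\Hom(F,F\otimes K_X)=H^{-2}(\bL_N|_F)$.
\end{lem}
The proof is in Section~\ref{sec:tech}.

For $(E,F)\in\fP\times N$ put $I=E\otimes(\det F)^{-1}$. Then $I\oplus F$ has
trivialized determinant. The twist is needed because $\det F$ can be
non-trivial over a derived base. It does not change $K$, $\tau$ or $\cG$,
since $\det F$ is trivialized over $U$.

\begin{lem}\label{lem:mult}
There is a square root $\cL_N$ of $K(F)$ on $N$, depending only on the
completion of $X$ along $C$, such that on $\fP\times N$
\[
\cL(I\oplus F)\otimes\cD(I,F)^{-1}\cong\cL\boxtimes\cL_N .
\]
\end{lem}
\begin{proof}
Let $\fN$ be the reduced stack of complexes $F$ supported on $C$ with
$F[1]\in{}^{-1}\!\Per(X/Y)$. It contains $N_{\mathrm{red}}$ by (\ref{eq:pF}).
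By Van den Bergh's equivalence, $\fN$ is a disjoint union of stacks
$[\mathrm{Rep}/\GL_r]$, where $\mathrm{Rep}$ is the reduced scheme of
$r$-dimensional representations of a finite-dimensional algebra. This affine
scheme has finitely many closed orbits, and their stabilizers are connected.
So its affine quotient is finite, and each connected component contains one
closed orbit. An equivariant \'etale double cover of such a component has two
closed orbits, hence is disconnected. Therefore $H^1(\fN,\bZ/2)=0$.

By (\ref{eq:sum}), $\cL(I\oplus F)\otimes\cD(I,F)^{-1}$ is a square root of
$K\tau\boxtimes K(F)$ on $\fP\times\fN$. Restricting to $E=\cO_X$ gives a
square root $\cL_\fN$ of $K(F)$, which is unique because $H^1(\fN,\bZ/2)=0$.
The two square roots on $\fP\times\fN$ differ by a $\bZ/2$-torsor. It is
trivial on each slice $\{E\}\times\fN$, and on each slice $\fP\times\{F\}$ by
Definition~\ref{def:or}. By the K\"unneth formula it is trivial. Finally,
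square roots of a line bundle and their isomorphisms extend uniquely from the
reduced truncation to a derived stack. So we can let $\cL_N$ be the extension
of $\cL_\fN|_{N_{\mathrm{red}}}$.
\end{proof}

Put $\bH^*(N)=H^*(N,\omega_N\otimes\cL_N^{-1})$. The truncation of $N$ is open
and closed in Simpson's stack of semistable sheaves, which has a projective
GIT quotient~\cite[Chapter~4]{HLe}. Hence $\bH^j(N)$ is finite-dimensional,
and zero for $j\ll0$. We define
\[
\sN_\mu(x,y)=\sum_{\substack{m,\gamma,j\\ m=-\mu H\cdot\gamma}}
\dim\bH^j(N(m,\gamma))\,t^jx^my^{-\gamma}.
\]
Its constant term is $1$, and all its other terms have $H\cdot\gamma>0$.

\subsection{Crossing one wall}
Put $\cA=K^{-1}\otimes\cL\otimes\cG$. For an open substack
$M\subset M_\mu(n,\beta)$, define
\[
\bH^*(M)=H^*(M,\omega_M\otimes\cA[K_X\cdot\beta]).
\]
The virtual dimension of $M$ is $-K_X\cdot\beta$. If $M$ is quasi-smooth, then
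$\bH^*(M)=H^*(M,\cL\otimes\cG)$ by (\ref{eq:gor}). For $M=M_\mu^\pm(n,\beta)$
this is zero in all but finitely many degrees, by Lemma~\ref{lem:image}.

\begin{prop}\label{prop:wall}
For each sign there is an isomorphism of graded vector spaces
\[
\bH^*(M_\mu(n,\beta))\cong\bigoplus_{m=-\mu H\cdot\gamma}
\bH^*\bigl(M^\pm_\mu(n-m,\beta+\gamma)\bigr)\otimes\bH^*(N(m,\gamma))[\mp m].
\]
\end{prop}
\begin{proof}
Fix the sign. Let $d=H\cdot\gamma>0$ and $m=-\mu d$, and put
$M=\{d^\pm\le d\}\subset M_\mu(n,\beta)$. We apply Theorem~\ref{thm:split} to
$M$, with the presentation of Subsection~\ref{subsec:strata}.

Let $Z$ be the stack of graded objects $I\oplus F$ in $M$, where $I$ has
weight $0$, and $F$ has weight $\mp1$ and satisfies $\chi(F)=-m$,
$[F]=\gamma$. These data determine the conjugacy class of $\lambda$, and cut
out a union of components of the fixed locus. Untwisting $I$ by $\det F$ gives
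\[
Z\cong M_\mu^\pm(n-m,\beta+\gamma)\times N(m,\gamma).
\]
The stack $S$ classifies the exact sequences (\ref{eq:HN}). We have
$\bT^+=\RHom(I,F)[1]$ for the sign $-$, and $\bT^+=\RHom(F,I)[1]$ for the sign
$+$. Since $\chi(I,F)=-\chi(F,I)=\chi(F)$, we get $\rk\bT^+=\mp m$. By
(\ref{eq:serre}), $\det(\bT^+)^{-1}\cong\cD(I,F)$ in both cases.

The sheaves in $M$ are torsion-free near $D$, so their restrictions to $D$ are
sheaves. By Serre duality on the Gorenstein surface $D$, the stack of perfect
complexes on $D$ is quasi-smooth at such points. So we may take $M_0$ to be
the product of this open substack with $B\Gm$. We now check the four
hypotheses.

(a) On truncations, $S\to M$ is a union of components of a relative Quot
scheme, so it is proper. It is injective and unramified by (\ref{eq:homvan}).
So it is a closed immersion, with image $\{d^\pm=d\}$.

(b) The group $H^2(\bT^+)$ is dual to $\Hom(F,I)$ for the sign $-$, and to
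$\Hom(I,F)$ for the sign $+$. It vanishes by (\ref{eq:homvan}).

(c) By (\ref{eq:sum}) and Lemma~\ref{lem:mult}, we have
$\cA_Z\cong\cA\boxtimes\cL_N^{-1}$. The cocharacter acts through the scalar
automorphisms of $F$. These act trivially on $K(F)$, and hence on $\cL_N$.

(d) Pull back the function $\xi$ of Lemma~\ref{lem:xi} to $Z$. The cone
$\Sigma$ classifies pairs $(E,\varphi)$ with
$\varphi\in\Hom(E,E\otimes K_X)_0$. At $I\oplus F$, the vector $d\xi$ is a
non-zero multiple of $0\oplus\Omega\cdot\mathrm{id}_F$, and its image has
degree $d$. Suppose that it lies in the closure of $\Sigma|_{M\setminus S}$.
Then it is the member $\varphi_0$ of a family $(E_s,\varphi_s)$ over a smooth
curve, whose general member has $d^\pm(E_s)<d$. The image of the total map
$\varphi$ is flat over the curve. Its general fiber is the image of
$\varphi_s$, and its special fiber surjects onto the image of $\varphi_0$. So
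the image of $\varphi_s$ has degree at least $d$. By Lemma~\ref{lem:image} we
get $d^\pm(E_s)\ge d$, a contradiction.

Theorem~\ref{thm:split} and the K\"unneth formula now show that $\bH^*(M)$ is
the direct sum of $\bH^*(M\setminus S)$ and the summand indexed by
$(m,\gamma)$. We use here that $K_X\cdot\gamma=0$. Induction on $d$, which is
bounded by Lemma~\ref{lem:bound}, finishes the proof.
\end{proof}

\subsection{The transformation formulas}
Put
\[
\Pi=\prod_{\mu<0}\frac{\sN_\mu(t^{-1}x,y)}{\sN_\mu(tx,y)}.
\]
Only finitely many factors contribute to a given monomial $x^my^{-\gamma}$.
The series $\Pi$ does not depend on $\cL$ or $\cG$. Every term of $\Pi-1$ has
$m>0$ and $H\cdot\gamma>0$.

\begin{prop}\label{prop:nc}
For $p=0,-1$, the groups $H^*(I_n(\pA,\beta),\cL\otimes\cG)$ are
finite-dimensional, and $\DT(\pA,\cG)=\DT(X,\cG)\cdot\Pi$.
\end{prop}
\begin{proof}
Fix $f_*\beta$ and an integer $n_0$, and consider the classes with $n\le n_0$
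and $H\cdot\beta\ge-n_0$. This range is preserved by
$(n,\beta)\mapsto(n-m,\beta+\gamma)$. By Lemma~\ref{lem:bound}, only finitely
many classes in it occur, and they have finitely many walls. We cross these
walls in increasing order.

For $\mu\ll0$ the moduli spaces are the projective $I_n(X,\beta)$, so their
cohomology is finite-dimensional. Suppose that the same holds for the spaces
$M_\mu^-$. By Proposition~\ref{prop:wall}, each $\bH^j(M_\mu)$ is then
finite-dimensional, and so is its summand $\bH^j(M_\mu^+)$. Let $\sZ_\mu^\pm$
be the generating series of the dimensions of $\bH^j(M_\mu^\pm(n,\beta))$.
Comparing the two signs in Proposition~\ref{prop:wall} gives
\[
\sZ_\mu^-\cdot\sN_\mu(t^{-1}x,y)=\sZ_\mu^+\cdot\sN_\mu(tx,y).
\]
The product of these identities over $\mu<0$ is
$\sZ_0^-=\DT(X,\cG)\cdot\Pi$. The series $\sN_0$ does not involve $x$, so
$\sZ_0^+=\sZ_0^-$. We conclude by Lemma~\ref{lem:ends}.
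\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Pi^+$ be the series $\Pi$ for $X^+$. The isomorphism of
Lemma~\ref{lem:Phi} identifies the perverse ideal sheaves on $X^+$ for $p=-1$
with those on $X$ for $p=0$. Applying Proposition~\ref{prop:nc} to $X$ and to
$X^+$, we obtain
\begin{equation}\label{eq:both}
\DT(X,\cG)\cdot\Pi=\DT(\pA,\cG)=\phi_*\bigl(\DT(X^+,\cG)\cdot\Pi^+\bigr).
\end{equation}
For $\cG=\cO$, the part with $f_*\beta=0$ reads
\begin{equation}\label{eq:both0}
\DT(X/Y)\cdot\Pi=\DT_0(\pA)=\phi_*\bigl(\DT(X^+/Y)\cdot\Pi^+\bigr).
\end{equation}

By Lemma~\ref{lem:bound}~(iii) for $X$ and for $X^+$, only finitely many
$\beta$ occur in each of the $\DT$ series once $n$ and $f_*\beta$ are fixed.
Let $\mathsf{R}=\bZ[t^{\pm1}][N_1(X/Y)][[x]]$. A non-empty subscheme contracted
by $f$ has $H^1(\cO)=0$, hence positive Euler characteristic. So $\DT(X/Y)$
and $\phi_*\DT(X^+/Y)$ lie in $1+x\mathsf{R}$. By (\ref{eq:both0}), the same
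holds for $\DT_0(\pA)$, $\Pi$ and $\phi_*\Pi^+$. Dividing (\ref{eq:both}) by
(\ref{eq:both0}) gives (\ref{main3}).

Next, (\ref{eq:both0}) gives
\[
\frac{\DT(X/Y)}{\phi_*\Pi^+}=\frac{\phi_*\DT(X^+/Y)}{\Pi}.
\]
The left side involves only $y^\beta$ with $H\cdot\beta\ge0$, and its part
with $\beta=0$ is $\DT_0(X)$. The right side involves only $y^\beta$ with
$H\cdot\beta\le0$, and its part with $\beta=0$ is $\DT_0(X^+)$. So both sides
equal $\DT_0(X)=\DT_0(X^+)$. Therefore
\begin{equation}\label{eq:Pi}
\Pi=\phi_*\DT'(X^+/Y),\qquad\phi_*\Pi^+=\DT'(X/Y).
\end{equation}
The first equality and (\ref{eq:both0}) give (\ref{main2}).

Finally, the isomorphism of completions in Subsection~\ref{subsec:flop}
identifies the stacks $N$ and the line bundles $\cL_N$ for $X$ and for $X^+$.
It preserves slopes up to a positive factor, since the relative Picard number
is one. Hence $\Pi=i\circ\phi_*\Pi^+$. With (\ref{eq:Pi}) and
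$\DT_0(X)=\DT_0(X^+)$, this gives (\ref{main1}).
\end{proof}

\begin{exam}
Suppose that $C$ is a single $(-1,-1)$-curve. The semistable sheaves on $C$
are the sheaves $\cO_C(a)^{\oplus d}$. Their stack is
$[\Spec\Sym(\mathfrak{gl}_d[2])/\GL_d]$, and the Poincar\'e series of
$\bH^*(N)$ is $t^{d^2}/\prod_{k=1}^d(1-t^{2k})$. By Euler's identity, the wall
with $\chi(\cO_C(a))=-m$ has
$\sN_\mu=\prod_{k\ge0}(1+t^{2k+1}x^my^{-[C]})$. So for any such $X$,
\[
\DT(\pA,\cG)=\DT(X,\cG)\cdot\prod_{m\ge1}\prod_{k=0}^{m-1}
\bigl(1+t^{2k+1-m}x^my^{-[C]}\bigr).
\]
At $t=-1$ the product becomes $\prod_m(1-(-x)^my^{-[C]})^m$, the factor which
appears in~\cite{Sz}.
\end{exam}

\section{Some technical lemmas}\label{sec:tech}

\subsection{Proof of Lemma~\ref{lem:bound}}
Let $\mathcal{B}$ be the set of sheaves $E\in\fP$ of class $(n,\beta)$ whose
torsion subsheaf $T$ lies in ${}^{-1}\cF$. It contains $M_\mu(n,\beta)$ for
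all $\mu\le0$. We first show that $\mathcal{B}$ is bounded.

The quotient $E/T$ is the ideal sheaf of a subscheme $\Gamma$ with
$[\Gamma]=\beta+[T]$ and $\chi(\cO_\Gamma)=n+\chi(T)\le n$. Let $k=0$ or $-1$.
The image of $f_*\cO_X(kH)\to f_*\cO_\Gamma(kH)$ has zero-dimensional
cokernel. This image is a quotient of a fixed sheaf on $Y$, and has cycle
class $f_*\beta$. So its Euler characteristic is bounded below, as one sees by
filtering it by twisted structure sheaves of subschemes of bounded degree.
Moreover $R^1f_*\cO_\Gamma(kH)$ is a quotient of the finite length sheaf
$R^1f_*\cO_X(kH)$. Hence there is $c$, depending only on $f_*\beta$, with
\[
\chi(\cO_\Gamma)\ge-c,\qquad\chi(\cO_\Gamma)-H\cdot[\Gamma]\ge-c .
\]
This proves (iii). It also bounds the degrees and Euler characteristics of
$\cO_\Gamma$ and $T$. The sheaf $T$ is pure and its maximal slope is at most
zero. So $\Gamma$ and $T$ lie in bounded families
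(see~\cite[Theorem~3.3.7]{HLe}), and $\mathcal{B}$ is bounded.

Now consider any bounded family of sheaves $E$. They are all quotients of one
sheaf $\cO_X(-kH)^{\oplus r}$. For a quotient $A\in\cC$ of $E$ we have
\[
\chi(A)-\deg A=\chi(A(-H))\ge-r\cdot\mathrm{length}\,R^1f_*\cO_X(-(k+1)H).
\]
So the quotients with $\chi(A)\le0$ have finitely many numerical classes. The
conditions on subsheaves can be tested on the torsion subsheaf and on its
maximal destabilizing subsheaf, which also have finitely many classes. Thus in
a family of finite type, the complement of $M_\mu$, or of $M_\mu^\pm$, is a
finite union of images of projective Quot schemes. This proves (i).

For $E\in\mathcal{B}$, let $\mu'(E)$ be the maximal slope of $T$, with
$\mu'(E)=-\infty$ if $T=0$. Let $\mu''(E)$ be the minimum of $1$ and the
slopes $\chi(A)/\deg A\le0$ of the quotients $A\in\cC$ of $E$. By the above,
these functions take finitely many values on $\mathcal{B}$. We have
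$E\in M_\mu$ if and only if $\mu'(E)\le\mu\le\mu''(E)$. The loci $M_\mu^-$ and
$M_\mu^+$ are obtained by making the first, resp.\ the second, inequality
strict. This proves (ii).\qed

\subsection{Proof of Lemma~\ref{lem:xi}}
Let $F$ be a family in $N$ over a derived affine scheme $T=\Spec A$. The line
bundle $\det F$ on $X\times T$ is trivialized over $U\times T$, and compatibly
over $X\times\Spec H^0(A)$. The logarithm identifies the fiber of
$\GL_1(A)\to\GL_1(H^0(A))$ with $\tau^{<0}A$, functorially in $A$. So $\det F$
with these trivializations is a point of the complex
$\RG_C(X,\cO_X)\otimes\tau^{<0}A[1]$. Apply $\tau^{<0}A\to A$ and the residue
map
\[
\RG_C(X,\cO_X)\xrightarrow{\ \Omega\ }\RG_C(X,K_X)\to\RG(X,K_X)\to\bC[-3].
\]
We obtain a point of $A[-2]$, functorially in $(T,F)$. This defines $\xi$.

The derivative of the determinant is the trace~\cite{STV}. So $d\xi$ sends
$v\in\Ext^3(F,F)$ to $\int_X\mathrm{tr}(\Omega\cdot v)$, up to a non-zero
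constant. This is the Serre pairing of $v$ with $\Omega\cdot\mathrm{id}_F$.\qed

\subsection{Proof of Proposition~\ref{prop:or}}
Torsors and gerbes under $\bZ/2$ on a stack are classified by the cohomology
of its topological realization. So the existence of square roots, and of
isomorphisms between them, are topological questions, as in~\cite{JU}. The
comparison map from algebraic to topological K-theory is natural and
multiplicative~\cite{Bl}. It takes $\RG(X,-)$ to a map $\pi_!$ which is linear
over the K-theory of the base and sends the class of a point to $1$.

We use the skeletal filtration $F^k$ of topological K-theory, which is
multiplicative. A class of rank zero lies in $F^2$. If its determinant is also
trivialized, it lies in $F^4$, since $BSU$ is 3-connected. In particular the
universal class $e=[E]-1$ on $X\times\fP$ lies in $F^4$, with leading term
$\pm c_2(E)$.

\medskip\noindent{\bf Step 1.} \emph{The line bundle $K\tau$ has a square
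root.}

By Serre duality, $\det\pi_!(e^\vee)=\det\pi_!(e\cdot K_X)$. So $K\tau$ equals
$\det\pi_!(e\cdot e^\vee)$ modulo squares. It suffices to show that the first
Chern class of the latter vanishes modulo $2$ on every closed real surface $T$
mapping to $\fP$. On the 8-manifold $X\times T$, the class $e\cdot e^\vee$
lies in $F^8$, with leading term $c_2(E)^2$. By Wu's formula, the number in
question is
\[
\int_{X\times T}c_2(E)^2=\int_{X\times T}v_4(X\times T)\,c_2(E)\pmod 2 .
\]
The total Wu class of $X\times T$ is $(1+v_2(X))(1+v_1(T))$, which has no term
of degree four. So the number is zero.

\medskip\noindent{\bf Step 2.} \emph{Let $F$ and $F'$ be supported on $C$, and
suppose that adding $F$ and adding $F'$ send a connected component $\fP_b$ to
the same component $\fP_a$. Then $F\cdot\cL\cong F'\cdot\cL$ on $\fP_b$, for
every square root $\cL$ on $\fP_a$.}

Take $E_0\in\fP_b$. There is a path from $E_0\oplus F$ to $E_0\oplus F'$, and
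$E_0\oplus E_0[1]$ deforms to zero. Adding $E_0[1]$, we get a path $F_s$,
$s\in J=[0,1]$, from $F$ to $F'$ in the stack of rank zero complexes with
trivialized determinant. We may arrange that the trivializations at the two
ends are the canonical ones, since they differ from these by constants.

By (\ref{eq:serre}), the line bundle $\cL(E\oplus F_s)\otimes\cD(E,F_s)^{-1}$
on $\fP_b\times J$ is a square root of
\[
K\tau(E)\otimes\det\pi_!\bigl((1+e^\vee)\cdot F_s\cdot\Xi\bigr).
\]
The second factor is trivialized over $\partial J$, where
$F_s\otimes\Xi=0$. With these trivializations, the two ends are $F\cdot\cL$
and $F'\cdot\cL$. So it suffices to extend the trivialization over $J$. The
obstruction lies in
$H^2(\fP_b\times J,\fP_b\times\partial J;\bZ)=H^1(\fP_b,\bZ)$, and can be
tested on loops $S^1\to\fP_b$.

The summand $1$ of $1+e^\vee$ contributes a class pulled back from
$H^2(J,\partial J)=0$. For the other summand, let $U'\subset U$ be a closed
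regular neighborhood of the support of $\Xi$. Then $F_s$ lies in
$F^4K(X\times J,U'\times\partial J)$. The class $\Xi$ lies in $F^2$ of the
K-theory of $X$ with supports in $U'$. Hence
\[
e^\vee\cdot F_s\cdot\Xi\in
F^{10}K(X\times S^1\times J,\ X\times S^1\times\partial J).
\]
This group is zero, because the space has dimension $8$.

\medskip\noindent{\bf Step 3.} \emph{Construction of the orientation.}

Call two components of $\fP$ equivalent if adding some $F$ supported on $C$
sends one to the other. This is an equivalence relation, since $F\oplus F[1]$
deforms to zero. In each equivalence class, choose a component $\fP_a$ and, by
Step~1, a square root $\cL_a$ on it. On an equivalent component $\fP_b$, put
$\cL=F\cdot\cL_a$, for any $F$ which sends $\fP_b$ to $\fP_a$. By Step~2 this
does not depend on $F$ up to isomorphism. Since
$F'\cdot(F\cdot\cL_a)\cong(F'\oplus F)\cdot\cL_a$, the square root $\cL$ is an
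orientation.\qed

\end{document}
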